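\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Prob{\mathbb{P}}
\newcommand\Exp{\mathbb{E}}
\newcommand\ind{\mathbf{1}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Fc{\mathcal{F}}
\newcommand\Gc{\mathcal{G}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Xc{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\sd{\mathbin{\triangle}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The optimal factor in the Dvoretzky--Kiefer--Wolfowitz inequality for halfspaces and other Vapnik--Chervonenkis classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
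\maketitle

\begin{abstract}
The empirical process indexed by a Vapnik--Chervonenkis class exceeds a level $\lambda$ with probability at most $e^{-2\lambda^2}$ times a polynomial in $\lambda$, whatever the distribution and the sample size. We identify the best possible factor. It is $\lambda^{-1}$ times the largest number of ways in which the class can split $\lambda^2$ points into two nearly equal parts. This holds up to logarithms for every class, and up to constants for halfspaces, balls and other regions with polynomial boundaries. For halfspaces in $\R^d$, $d\ge2$, it follows that Talagrand's factor $\lambda^{2d-1}$ can be improved by a power, that the factor $\lambda^{2d-2}$ familiar from orthants is too small, and that $\lambda^{2d-2+o(1)}$ is correct if and only if the halving hyperplane conjecture is true. For discs and conics in the plane, the exact orders are $\lambda^4$ and $\lambda^8$.
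\end{abstract}

\section{Introduction}\label{sec:intro}

Uniform bounds on the difference between frequencies and probabilities are used throughout statistics. They provide confidence bands, conservative critical values for tests of Kolmogorov--Smirnov type, error bounds for classifiers \citep{VC71} and error bounds for the halfspace depth \citep{BF16}. In all these applications, it matters that the bound does not depend on the underlying distribution.

To be specific, let $\Cc$ be a class of sets, let $P_n$ be the empirical measure of independent observations $X_1,\dots,X_n$ with law $P$, and put
\begin{equation}\label{eq:T}
T(\lambda)=\sup_{n\ge1}\,\sup_{P}\ \Prob\Big\{\sqrt n\,\sup_{C\in\Cc}|P_n(C)-P(C)|>\lambda\Big\}.
\end{equation}
Thus $T$ is the best tail bound that is valid for all $n$ and $P$. For half-lines, $T(\lambda)\le2e^{-2\lambda^2}$ by the inequality of \citet{DKW56} and \citet{Mas90}. For richer classes, the factor $e^{2\lambda^2}T(\lambda)$ is usually unbounded, and the problem is to find its order of growth.

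Work on this problem goes back to \citet{Kie61}, who obtained the exponent $2-\eps$ for orthants in $\R^d$. For general Vapnik--Chervonenkis (VC) classes, \citet{Dev82} reached the exponent $2$ with a factor polynomial in $n$, and \citet{Ale84} and \citet{Mas86} did so with a factor polynomial in $\lambda$. The best general bound we know of is that of \citet{Tal94}. Combined with the packing lemma \citep{Hau95,Mat99}, it gives the factor $\lambda^{2d-1}$ whenever $\Cc$ cuts $O(m^d)$ subsets out of $m$ points, as is the case for halfspaces in $\R^d$. Smaller factors are known in special situations. \citet{AB86} showed that $\lambda^{2d-2}$ suffices for the Gaussian limit indexed by orthants, uniformly in $P$. \citet{AS87} found the corresponding power $2$ for halfplanes when $P$ is uniform on a square. \citet{Tal94} also obtained smaller powers for a given $P$, under a hypothesis on the covering numbers of the sets whose probability is close to $1/2$. As far as we know, the optimal factor in \eqref{eq:T} has not been identified for a general class, nor even for halfplanes.

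We show that the answer is combinatorial. Let $N(m)$ be the largest number of subsets of size $m/2\pm\sqrt m$ that $\Cc$ cuts out of $m$ points. Then $e^{2\lambda^2}T(\lambda)$ is at most a constant times $\lambda^{-1}N(\lceil\lambda^2\rceil)$, and this is sharp up to a power of $\log\lambda$ for every VC class. In particular, the optimal power of $\lambda$ is determined by the growth of $N$. Our second result removes the logarithm for halfspaces and, more generally, for the positivity sets of any finite-dimensional space of polynomials that contains the constants.

For halfspaces, this ties the statistical problem to the halving hyperplane problem of \citet{ELSS73}. For halfplanes, for instance, we obtain
\[
\lambda^2e^{c\sqrt{\log\lambda}}\ \le\ e^{2\lambda^2}T(\lambda)\ \le\ K\lambda^{7/3}
\]
for large $\lambda$. Hence neither of the two natural candidates $\lambda^2$ and $\lambda^3$ is correct. We do not compute the numerical value of the optimal power for halfspaces. We prove that deciding whether it equals $2d-2$ is equivalent to deciding the halving hyperplane conjecture.

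Section~\ref{sec:not} collects notation and the known results used in the proofs. General VC classes are treated in Section~\ref{sec:vc} and classes with polynomial boundaries in Section~\ref{sec:poly}. Section~\ref{sec:ill} contains the applications to halfspaces, discs and conics. The proofs are given in three appendices.

\section{Notation and auxiliary results}\label{sec:not}

Throughout, $\Cc$ is a class of measurable subsets of a space $\Xc$. The \emph{trace} of $C\in\Cc$ on points $x_1,\dots,x_m$, which need not be distinct, is $\{i:x_i\in C\}$. We assume that $\Cc$ has VC dimension at most $v$, where $v\ge1$, so that it has at most $(m+1)^v$ traces on $m$ points by Sauer's lemma. We also assume that $\Cc$ contains a set other than $\emptyset$ and $\Xc$, and that its indicators are pointwise limits of sequences from a fixed countable subclass. A trace $S$ is called \emph{balanced} if
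\[
\big|\,|S|-m/2\,\big|\le\sqrt m ,
\]
and $N(m)$ is the maximum over $x_1,\dots,x_m$ of the number of distinct balanced traces. Note that $N(m)\ge1$. We write $m_\lambda=\lceil\lambda^2\rceil$.

The letters $c$, $K$ and $\lambda_0$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $v$ (or on $d$, once it has been introduced). The symbol $\asymp$ means equality up to such constants. We use the following published results.

\begin{itemize}
\item[(F1)] \citep{Hau95}. If $(\theta_1,\dots,\theta_m)$ is a random element of a subset of $\{0,1\}^m$ of VC dimension at most $v$, then $\sum_i\Exp\Var(\theta_i\mid\theta_j,\,j\ne i)\le v$.

\item[(F2)] \citep{Alo83,Fra83}. For every family $\Fc$ of subsets of a finite set, there is a family $\Gc$ that is closed under taking subsets and satisfies $|\Gc|=|\Fc|$ and $|\{S\cap R:S\in\Gc\}|\le|\{S\cap R:S\in\Fc\}|$ for all $R$.

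\item[(F3)] \citep{Bou02}. Let $Y_1,\dots,Y_k$ be i.i.d.\ with law $Q$, and let $Z=\max_{g}|\sum_i\{g(Y_i)-Qg\}|$, where $g$ ranges over finitely many functions with $|g-Qg|\le1$ and $\Var g(Y_1)\le\delta$. Then, for $\theta\ge0$,
\[
\log\Exp e^{\theta Z}\le\theta\,\Exp Z+(k\delta+2\Exp Z)(e^\theta-1-\theta).
\]

\item[(F4)] \citep{Tal94,GG01}. Define $Z$ in the same way for functions $g=\ind_C-\ind_{C'}$ with $C,C'\in\Cc\cup\{\emptyset\}$ and $Qg^2\le\delta\le1$. Then
\[
\Exp Z\le K\big\{\sqrt{k\delta\log(2/\delta)}+\log(2/\delta)\big\}.
\]

\item[(F5)] \citep{CW89}. Any $m$ points of $\R^d$ can be ordered so that every halfspace separates at most $Km^{1-1/d}$ pairs of consecutive points.
\end{itemize}

\section{Tail bounds for arbitrary VC classes}\label{sec:vc}

We first explain why $N$ appears. A single set of probability $1/2+O(1/\lambda)$ contributes about $\lambda^{-1}e^{-2\lambda^2}$ to \eqref{eq:T}, and other sets contribute much less. Two sets that differ by less than $\lambda^{-2}$ in probability tend to exceed the level together. One should therefore count the nearly balanced sets at resolution $\lambda^{-2}$, which is the resolution of a sample of size $\lambda^2$. The next theorem, whose proof is in Appendix~\ref{app:upper}, turns this count into a bound.

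\begin{theorem}\label{thm:upper}
For all $\lambda\ge1$,
\[
T(\lambda)\le K\,\frac{N(m_\lambda)}{\lambda}\,e^{-2\lambda^2}.
\]
\end{theorem}

Bounding $N(m)$ by the number of all traces gives back Talagrand's factor $\lambda^{2d-1}$. For half-lines, $N(m)\le2\sqrt m+1$, and we recover the Dvoretzky--Kiefer--Wolfowitz inequality with an unspecified constant. The following converse is established in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
For all $\lambda\ge\lambda_0$,
\[
T(\lambda)\ge(\log\lambda)^{-K}\,\frac{N(m_\lambda)}{\lambda}\,e^{-2\lambda^2}.
\]
\end{theorem}

Together, the two theorems give the optimal power for every class.

\begin{cor}\label{cor:power}
Let $\gamma=\limsup_{m\to\infty}\log N(m)/\log m$. The infimum of all $a\in\R$ such that $T(\lambda)=O(\lambda^ae^{-2\lambda^2})$ as $\lambda\to\infty$ is $2\gamma-1$.
\end{cor}

\section{Tail bounds for classes with polynomial boundaries}\label{sec:poly}

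Let $V$ be a vector space of real polynomials on $\R^\ell$ that contains the constants and has dimension $d+1\ge2$. In this section,
\[
\Cc=\Cc_V=\big\{\{f\ge0\}:f\in V\big\}.
\]
This class satisfies the assumptions of Section~\ref{sec:not} with $v=d+1$. The affine functions on $\R^d$ give the halfspaces.

We say that $r\ge d+1$ points are in \emph{general position} if no nonzero $f\in V$ vanishes at $d+1$ of them. Such configurations form a dense open set, since they are defined by the nonvanishing of finitely many nonzero polynomials. A \emph{facet} of such a configuration is a nonzero $f\in V$, taken up to positive multiples, that vanishes at $d$ of the points. Each set of $d$ points thus gives two facets. The \emph{level} of $f$ is the number of points at which $f>0$. Let $\Phi(m)$ be the largest number of facets with level in $[m/2-2\sqrt m,\,m/2+2\sqrt m]$ that $m$ points in general position can have.

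For these classes the logarithm in Theorem~\ref{thm:lower} can be removed.

\begin{theorem}\label{thm:poly}
For $\Cc=\Cc_V$ and $\lambda\ge\lambda_0$,
\[
T(\lambda)\ \asymp\ \frac{N(m_\lambda)}{\lambda}\,e^{-2\lambda^2}\ \asymp\ \frac{\Phi(m_\lambda)}{\lambda}\,e^{-2\lambda^2}.
\]
\end{theorem}

The nearly least favorable distributions are obtained by replacing each point of a suitable configuration by a short segment. The next proposition measures the effect of this construction. It is proved in Appendix~\ref{app:lower}, together with the theorem.

\begin{prop}\label{prop:segments}
Let $a\ge1$, $\lambda\ge\lambda_0$ and $\lambda\le r\le\lambda^2/(6d\log\lambda)$. Suppose that $r$ points in general position have $F$ facets whose levels are within $ar/\lambda$ of $r/2$. Then
\[
T(\lambda)\ge c\,F\,(\lambda^2/r)^d\,\lambda^{-1}e^{-2\lambda^2}.
\]
Here $c$ and $\lambda_0$ depend only on $a$ and $d$.
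\end{prop}

\begin{remark}[The Gaussian limit]
All our lower bounds are proved by choosing $P$ as a function of $\lambda$ and then letting $n\to\infty$. They therefore hold also for the worst-case tail of the $P$-Brownian bridge indexed by $\Cc$.
\end{remark}

\section{Illustrations}\label{sec:ill}

Consider first halfspaces in $\R^d$, $d\ge2$. A facet of $r$ points is \emph{halving} if its level is $(r-d)/2$. Let $h_d(x)$ be the largest number of halving facets of at most $x$ points in general position. The halving hyperplane conjecture, due in the plane to \citet{ELSS73}, states that $h_d(x)=x^{d-1+o(1)}$; see \citet[Chapter~11]{Mat02} for background. The following corollary is derived in Appendix~\ref{app:half}.

\begin{cor}\label{cor:half}
For halfspaces in $\R^d$, $d\ge2$, and $\lambda\ge\lambda_0$,
\begin{equation}\label{eq:halving}
c\,\lambda^{d-1}h_d(\lambda)\ \le\ e^{2\lambda^2}T(\lambda)\ \le\ K\,h_d(3\lambda^2).
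\end{equation}
In particular, $T(\lambda)=\lambda^{2d-2+o(1)}e^{-2\lambda^2}$ if and only if $h_d(x)=x^{d-1+o(1)}$. Unconditionally, there is $\eps_d>0$ such that
\begin{equation}\label{eq:explicit}
\lambda^{2d-2}e^{c\sqrt{\log\lambda}}\ \le\ e^{2\lambda^2}T(\lambda)\ \le\ K\lambda^{2d-1-\eps_d},
\end{equation}
and one can take $\eps_2=2/3$.
\end{cor}

By the lower bound in \eqref{eq:explicit}, the distribution-free inequality of \citet{AB86} does not extend from orthants to halfspaces. The upper bound applies to the uniform error of the empirical halfspace depth, which is at most the supremum of $|P_n-P|$ over halfspaces. Since only $\lambda\le\sqrt n$ is relevant, it improves on the factor $n^{3(d-1)/2}$ of \citet{BF16}, and it needs none of their assumptions on $P$.

\begin{remark}[Recent work on $k$-sets]
Theorem~\ref{thm:poly} converts any bound on the number of facets in a band of levels into a tail bound. For example, the bound for bands in $\R^3$ in the preprint arXiv:2612.48367 gives the factor $\lambda^{9/2-\eps}$ for some $\eps>0$. Dey's bound $h_2(x)=O(x^{4/3})$ was recently improved by an unspecified power \citep{OAI26}. Our proofs use neither result.
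\end{remark}

There are also natural classes for which the facets can be counted exactly. If $V$ is spanned by $1$, $x$, $y$ and $x^2+y^2$, any $m$ generic points of the plane have $2(j+1)(m-j-2)$ facets of level $j$. If $V$ consists of all bivariate polynomials of degree at most two, they have $2\binom{j+2}{2}\binom{m-j-3}{2}$. See \citet{Ard04} and \citet{LR22}. Small perturbations do not change levels, so $\Phi(m)\asymp m^{5/2}$ and $\Phi(m)\asymp m^{9/2}$, respectively. In the first case, every member of $\Cc_V$ or its complement is a pointwise limit of closed discs, so the discs have the same function $T$ as $\Cc_V$. Theorem~\ref{thm:poly} therefore gives the following.

\begin{cor}\label{cor:discs}
For $\lambda\ge\lambda_0$, we have $T(\lambda)\asymp\lambda^4e^{-2\lambda^2}$ for discs in the plane, and $T(\lambda)\asymp\lambda^8e^{-2\lambda^2}$ for the planar regions defined by one quadratic inequality.
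\end{cor}

\appendix

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Put $p_0=1/100$ and $I_0=[p_0,1-p_0]$. We need three lemmas. The first moves a family of sets of nearly equal probability to probability $1/2$.

\begin{lemma}\label{lem:center}
Let $u\in I_0$ and $0<\eta\le p_0/2$. Let $\Fc$ be a finite family of sets with $|P(C)-u|\le\eta$ for all $C\in\Fc$. Then there are a probability measure $Q\ge P/2$ and a subfamily $\Fc'$ with $|\Fc'|\ge|\Fc|/200$ such that $|Q(C)-1/2|\le\eta$ for all $C\in\Fc'$.
\end{lemma}

\begin{proof}
Passing to complements if necessary, assume $u\ge1/2$. Since $P(C^c)\ge1/200$ for all $C\in\Fc$, some point $z$ lies outside at least $|\Fc|/200$ of the sets. Let $\Fc'$ consist of these sets, and put $Q=P/(2u)+\{1-1/(2u)\}\delta_z$. Then $Q(C)=P(C)/(2u)$ for $C\in\Fc'$.
\end{proof}

The second lemma bounds packings by balanced traces. Its first step is the argument of \citet{Hau95}, which was adapted to sets of restricted size in the shallow packing lemma; see \citet{Mus16}.

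\begin{lemma}\label{lem:packing}
There are $m_0$ and $K_0\ge1$, depending only on $v$, such that the following hold for $m\ge m_0$.
\begin{itemize}
\item[(i)] Let $u\in I_0$ and $\Fc\subset\Cc$. If $|P(C)-u|\le m^{-1/2}$ for all $C\in\Fc$, and $P(C\sd C')\ge1/(4m)$ for all distinct $C,C'\in\Fc$, then $|\Fc|\le K_0N(m)$.
\item[(ii)] If $m\le m'\le4m$, then $N(m')\le K_0N(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), we may assume that $\Fc$ is finite and nonempty. Take $Q$ and $\Fc'$ from Lemma~\ref{lem:center} with $\eta=m^{-1/2}$. Distinct members of $\Fc'$ satisfy $Q(C\sd C')\ge1/(8m)$. Let $Y_1,Y_2,\dots$ be i.i.d.\ with law $Q$, and let $\tau_k$ be the number of traces of $\Fc'$ on $Y_1,\dots,Y_k$.

Put $M=32vm$. Let $\Theta$ be uniform on $\Fc'$ and independent of the $Y_i$, and put $\theta_i=\ind_\Theta(Y_i)$. Choose $\Theta'$ uniformly among the members of $\Fc'$ that have the same trace as $\Theta$ on $Y_1,\dots,Y_M$. By (F1), applied conditionally on the $Y_i$, and by exchangeability,
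\[
\frac{v}{M+1}\ge\Exp\Var(\theta_{M+1}\mid\theta_1,\dots,\theta_M,Y_1,\dots,Y_{M+1})
=\frac12\,\Exp\,Q(\Theta\sd\Theta')\ge\frac{\Prob(\Theta\ne\Theta')}{16m}.
\]
Since $\Prob(\Theta=\Theta')=\Exp\tau_M/|\Fc'|$, we get $\Exp\tau_M\ge|\Fc'|/2$.

Next, put $k=\lfloor m/2\rfloor$ and apply (F2) to the traces on $Y_1,\dots,Y_M$. The resulting family $\Gc$ shatters each of its members, so these have at most $v$ elements. Each of them is contained in a uniformly random $k$-subset $R$ of $\{1,\dots,M\}$ with probability at least $\{(k-v)/M\}^v$. For large $m$, this is at least $c_0=(128v)^{-v}$. By (F2), the number of members of $\Gc$ contained in $R$ is at most the number of traces of $\Fc'$ on $(Y_i)_{i\in R}$. Hence
\[
\Exp\tau_k\ge c_0\,\Exp\tau_M\ge c_0|\Fc'|/2 .
\]
Call $C\in\Fc'$ good if $|\sum_{i\le k}\ind_C(Y_i)-kQ(C)|\le\sqrt{m/c_0}$. By Chebyshev's inequality, the expected number of sets that are not good is at most $c_0|\Fc'|/8$. We can therefore fix values of $Y_1,\dots,Y_k$ on which at least $c_0|\Fc'|/4$ good sets have distinct traces.

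Now add $m-k$ independent points with law $Q$. The traces of these good sets remain distinct. For each of them, the size of the trace minus $m/2$ is the sum of a constant of modulus at most $\sqrt{m/c_0}+\sqrt m$ and a centered binomial variable with variance in $[m/16,m/4]$. By the Berry--Esseen theorem, the trace is balanced with probability at least $c$ when $m$ is large. Taking expectations gives $N(m)\ge c\,c_0|\Fc'|/4$, which proves (i).

For (ii), take $m'$ points that attain $N(m')$ and one set for each balanced trace. Then apply (i) with $u=1/2$ to the empirical measure of these points.
\end{proof}

The third lemma is a binomial estimate. It supplies the factor $\lambda^{-1}$.

\begin{lemma}\label{lem:binomial}
Let $p\in I_0$, $0<t\le1$ and $\lambda=t\sqrt n$, and let $Z+np$ be binomial with parameters $n$ and $p$. Then, with absolute constants,
\[
\Exp\min\{1,e^{8t(Z-nt)}\}\le\frac K\lambda\exp\big[-2\lambda^2-c\lambda^2\{(p-1/2)^2+t^2\}\big].
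\]
\end{lemma}

\begin{proof}
Put $\psi(s)=n^{-1}\log\Exp e^{sZ}$, $s_0=\log\{(1-p)/p\}$ and $q_s=1/(1+e^{s_0-s})$. Since $\min(1,e^{8ty})=e^{4ty-4t|y|}$, the left-hand side equals
\[
e^{n\psi(4t)-4\lambda^2}\,\Exp e^{-4t|B-np-nt|},
\]
where $B$ is binomial with parameters $n$ and $q_{4t}$. The latter parameter is bounded away from $0$ and $1$, so the atoms of $B$ have mass at most $K/\sqrt n$. Summing two geometric series bounds the last expectation by $K/(t\sqrt n)=K/\lambda$.

For $0\le s\le4$, we have $\psi''(s)=1/4-(q_s-1/2)^2\le1/4-c(s-s_0)^2$, because $s-s_0$ stays bounded. Integrating twice gives, for $0\le\theta\le4$,
\[
\psi(\theta)\le\frac{\theta^2}8-\frac{c\,\theta^2}{2}\Big\{\Big(s_0-\frac\theta3\Big)^2+\frac{\theta^2}{18}\Big\}.
\]
The expression in braces is a positive definite quadratic form in $(s_0,\theta)$. It remains to take $\theta=4t$ and to use $|s_0|\ge4|p-1/2|$.
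\end{proof}

The idea of splitting the class into pieces of diameter about $\lambda^{-2}$, and of conditioning on one set in each piece, is taken from \citet{Tal94}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:upper}]
Since $N\ge1$, we may assume that $\lambda$ is large. We may also assume that $t=\lambda/\sqrt n\le1$, since otherwise the probability in \eqref{eq:T} is zero. Write $m=m_\lambda$ and $Z_C=n\{P_n(C)-P(C)\}$. The class of complements has the same VC dimension and the same function $N$. By this symmetry and monotone convergence, it suffices to bound $\Prob(\max_{C}Z_C>nt)$, where $C$ ranges over an arbitrary finite subfamily of $\Cc$. All sets below are taken from this subfamily.

\medskip\noindent\emph{Step 1: sets of extreme probability.}
Let $Z^*$ be the maximum of $|Z_C|$ over the sets with $P(C)\notin I_0$. Their indicators have variance at most $p_0$, and $\Exp Z^*\le K\sqrt n$ by (F4). Apply (F3) with $\theta=4t$, and note that $e^{4t}-1-4t\le50t^2$. This gives
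\[
\Prob(Z^*>nt)\le\exp(-4\lambda^2+\lambda^2/2+K\lambda)\le K\lambda^{-1}e^{-2\lambda^2}.
\]

\medskip\noindent\emph{Step 2: nets.}
For $k\in\Z$, let $\Cc_k$ consist of the sets with $P(C)\in I_0$ and $k\le\sqrt m\{P(C)-1/2\}<k+1$. Fix $k$, and put
\[
\delta_j=4^{-j}/m,\qquad J=\lfloor\log_2\min(\lambda,1/t)\rfloor .
\]
For $0\le j\le J$, let $\Nc_j$ be a maximal subfamily of $\Cc_k$ whose members have mutual distances $P(C\sd C')\ge\delta_j$. The probabilities of the members of $\Cc_k$ lie in $2^j$ subintervals of $I_0$ of length at most $(4^jm)^{-1/2}$. Lemma~\ref{lem:packing} therefore yields, with $L=2K_0$,
\[
|\Nc_j|\le2^jK_0N(4^jm)\le K_0L^jN(m).
\]
Assign to each $C\in\Cc_k$ a set $\pi C\in\Nc_J$ within distance $\delta_J$. For $j\ge1$, assign to each member of $\Nc_j$ a parent in $\Nc_{j-1}$ within distance $\delta_{j-1}$. Starting from $\pi C$ and following parents, we reach a set $A\in\Nc_0$, the \emph{root} of $C$. It satisfies $P(C\sd A)\le2/m\le p_0$. Let $n_j(A)$ be the number of descendants of $A$ in $\Nc_j$, and put $W(A)=1+\sum_{j=1}^J(2L)^{-j}n_j(A)$. Then
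\begin{equation}\label{eq:weights}
\sum_{A\in\Nc_0}W(A)=\sum_{j=0}^J(2L)^{-j}|\Nc_j|\le2K_0N(m).
\end{equation}

\medskip\noindent\emph{Step 3: conditioning on a root.}
Fix a root $A$ and put $p=P(A)$. Let $\Exp_A$ denote conditional expectation given $\ind_A(X_1),\dots,\ind_A(X_n)$. Under this conditioning, the observations are independent and form two groups, with laws $P(\cdot\mid A)$ and $P(\cdot\mid A^c)$. Both laws are bounded by $P/p_0$. Put $\tilde Z(g)=\sum_i\{g(X_i)-\Exp_Ag(X_i)\}$. Then $\tilde Z(\ind_A)=0$ and
\[
Z_C=\kappa_CZ_A+\tilde Z(\ind_C),\qquad\kappa_C=P(C\mid A)-P(C\mid A^c).
\]
If $C$ has root $A$, then $1\ge\kappa_C\ge1-P(C\sd A)/p_0\ge0$. Telescoping along the chain from $C$ to $A$ gives
\begin{equation}\label{eq:chain}
Z_C\le(Z_A)_++R,\qquad R=\sum_{j=1}^JR_j+R'.
\end{equation}
Here $R_j$ is the maximum of $0$ and of the $n_j(A)$ variables $\tilde Z(\ind_B-\ind_{B'})$, where $B\in\Nc_j$ is a descendant of $A$ and $B'$ is its parent. The variable $R'$ is the maximum of $|\tilde Z(\ind_C-\ind_{\pi C})|$ over the sets $C$ with root $A$.

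\medskip\noindent\emph{Step 4: exponential moments of $R$.}
Each variable in the definition of $R_j$ is a sum of $n$ conditionally independent centered terms, bounded by $2$ and with variances at most $\delta_{j-1}/p_0$. For $0\le\theta\le16$, its conditional moment generating function is thus at most $\exp(K\theta^2n\delta_j)$. We take $\theta=16\cdot2^jt\le16$, for which $\theta^2n\delta_j\le256$, and obtain
\[
\Exp_A\exp(16\cdot2^jtR_j)\le1+Kn_j(A).
\]
Now use the convexity of the exponential function, with weights $2^{-j}$ at the points $16\cdot2^jtR_j-j\log(2L)$ and the remaining weight at $0$. Since $\sum_jj2^{-j}\le2$, this gives
\begin{equation}\label{eq:links}
\Exp_A\exp\Big(16t\sum_{j=1}^JR_j\Big)\le(2L)^2\Big[1+\sum_{j=1}^J2^{-j}(2L)^{-j}\{1+Kn_j(A)\}\Big]\le KW(A).
\end{equation}

Next, $R'\le R'_1+R'_2$, where $R'_1$ and $R'_2$ are the corresponding maxima for the two groups of observations. They are conditionally independent. Apply (F4) with $\delta=\delta_J/p_0\in[\lambda^{-4},1]$. Since $2^{-J}\le2\max(1/\lambda,t)$,
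\[
t\,\Exp_AR'_i\le K\big(2^{-J}\sqrt{\log\lambda}+t\log\lambda\big)\le K(1+t\lambda).
\]
Moreover, $t^2n\delta\le1/p_0$. Hence (F3), applied to $R'_i/2$ with $\theta=32t$, gives $\log\Exp_Ae^{16tR'_i}\le K(1+t\lambda)$. Together with \eqref{eq:links} and the Cauchy--Schwarz inequality, this shows that
\begin{equation}\label{eq:mgf}
\Exp_Ae^{8tR}\le KW(A)e^{Kt\lambda}.
\end{equation}

\medskip\noindent\emph{Step 5: summation.}
By \eqref{eq:chain}, \eqref{eq:mgf} and the conditional Markov inequality, the probability that $Z_C>nt$ for some $C$ with root $A$ is at most
\[
KW(A)e^{Kt\lambda}\Big[e^{-8\lambda^2}+\Exp\min\{1,e^{8t(Z_A-nt)}\}\Big].
\]
We apply Lemma~\ref{lem:binomial}, in which we may assume $c\le1$, so that its bound also covers the term $e^{-8\lambda^2}$. The quantity $Kt\lambda-ct^2\lambda^2$ is bounded above, and $\lambda^2(p-1/2)^2\ge(|k|-1)_+^2/2$. The last display is therefore at most
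\[
KW(A)\,\lambda^{-1}\exp\{-2\lambda^2-c(|k|-1)_+^2\}.
\]
Summing over $A$ with \eqref{eq:weights}, and then over $k\in\Z$, completes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{thm:lower}, Proposition~\ref{prop:segments} and Theorem~\ref{thm:poly}}\label{app:lower}

All three lower bounds rest on the following second moment estimate.

\begin{lemma}\label{lem:second}
Let $a\ge1$ and $\lambda\ge4a$. Let $Q$ be a probability measure and $\Fc\subset\Cc$ a finite family such that, for every $C\in\Fc$,
\[
|Q(C)-1/2|\le a/\lambda\qquad\text{and}\qquad\sum_{C'\in\Fc}e^{-\lambda^2Q(C\sd C')}\le a .
\]
Then $T(\lambda)\ge c\,|\Fc|\,\lambda^{-1}e^{-2\lambda^2}$, where $c$ depends only on $a$.
\end{lemma}

\begin{proof}
Assume that $\Fc$ is nonempty. Let $(G_C)_{C\in\Fc}$ be centered Gaussian with covariances $Q(C\cap C')-Q(C)Q(C')$, and let $Y$ be the number of $C$ with $G_C>\lambda$. By the central limit theorem and the portmanteau theorem, $T(\lambda)\ge\Prob(Y>0)$.

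Since $1/4-a^2/\lambda^2\le\Var G_C\le1/4$, we have $\Exp Y\ge c|\Fc|\lambda^{-1}e^{-2\lambda^2}$. For $C,C'\in\Fc$, put $\rho=Q(C\sd C')$. As $|Q(C)-Q(C')|\le\min(\rho,1/2)$,
\[
\Var(G_C-G_{C'})=\rho-\{Q(C)-Q(C')\}^2\ge\rho/2 .
\]
Hence $\Var(G_C+G_{C'})\le1-\rho/2$, and
\[
\Prob(G_C>\lambda,\,G_{C'}>\lambda)\le\Prob(G_C+G_{C'}>2\lambda)\le\lambda^{-1}e^{-2\lambda^2-\lambda^2\rho}.
\]
Thus $\Exp Y^2\le a|\Fc|\lambda^{-1}e^{-2\lambda^2}$, and the claim follows from $\Prob(Y>0)\ge(\Exp Y)^2/\Exp Y^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lower}]
Put $r=\lfloor\lambda^2/(8v\log\lambda)\rfloor$. Take $r$ points that attain $N(r)$, let $P$ be their empirical measure, and choose one set for each balanced trace. The probabilities of these sets lie within $r^{-1/2}$ of $1/2$. At least $cN(r)/\sqrt{\log\lambda}$ of them therefore lie in one interval of length $1/\lambda$. Lemma~\ref{lem:center} gives a measure $Q$ and a family $\Fc$ such that
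\[
|\Fc|\ge cN(r)/\sqrt{\log\lambda},\qquad|Q(C)-1/2|\le1/\lambda,\qquad Q(C\sd C')\ge1/(2r)
\]
for all $C\in\Fc$ and all $C'\in\Fc\setminus\{C\}$. Since $|\Fc|\le(r+1)^v\le\lambda^{2v}$ and $e^{-\lambda^2/(2r)}\le\lambda^{-4v}$, Lemma~\ref{lem:second} applies with $a=2$. Finally, $\lceil\log_4(m_\lambda/r)\rceil$ applications of Lemma~\ref{lem:packing}(ii) give $N(m_\lambda)\le(\log\lambda)^KN(r)$.
\end{proof}

The next proof spreads a finite configuration into a distribution. \citet{BS94} used a construction of this kind in their study of the expected number of halving lines.

\begin{proof}[\bf Proof of Proposition~\ref{prop:segments}]
Let $\varphi=(\varphi_0,\dots,\varphi_d)$ be a basis of $V$. For $y=(y_1,\dots,y_d)$, put
\[
f_y(x)=\det\{\varphi(x),\varphi(y_1),\dots,\varphi(y_d)\}.
\]
The facets of the given points $x_1,\dots,x_r$ are the functions $\pm f_y$, where $y$ runs through the $d$-subsets of the configuration.

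We first check that $\nabla f_y(y_1)$, which is polynomial in $y$, is not identically zero. Fix $y_2,\dots,y_d$ such that $\varphi(y_2),\dots,\varphi(y_d)$ are linearly independent. Then $f_y(x)=g(x)h(y_1)-h(x)g(y_1)$ for two linearly independent $g,h\in V$. The gradient in question is $h\nabla g-g\nabla h$, evaluated at $y_1$. It cannot vanish identically, because $g/h$ is not constant on any open set. After a small perturbation, which preserves general position and all levels, every facet therefore has a nonzero gradient at each of its $d$ zeros in the configuration. Choose a vector $w$ that is orthogonal to none of these gradients.

For small $\eps>0$, the segments $\sigma_i=\{x_i+\eps sw:0\le s\le1\}$ are disjoint. Let $Q$ put mass $1/r$ uniformly on each of them. Consider a facet $f=\pm f_y$ with $y=(x_i)_{i\in I}$. For $s\in[0,1]^I$, define $f^s$ in the same way, with the same sign, from the points $(x_i+\eps s_iw)_{i\in I}$. As $\eps\to0$, $f^s\to f$ in $V$, uniformly in $s$. We can thus fix $\eps$ so that the following hold for every facet and every $s$:
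\begin{itemize}
\item for $i\notin I$, the function $f^s$ has the sign of $f(x_i)$ on all of $\sigma_i$;
\item for $i\in I$, it vanishes at $x_i+\eps s_iw$ and is strictly monotone along $\sigma_i$, in a direction that does not depend on $s$.
\end{itemize}

Let $\Gamma=[1/3,2/3]\cap(r/\lambda^2)\Z$. For large $\lambda$, we have $\lambda^2/(4r)\le|\Gamma|\le\lambda^2/r$. Let $\Fc$ consist of the sets $C(f,s)=\{f^s\ge0\}$, where $f$ is one of the $F$ given facets and $s\in\Gamma^I$. If $f$ has level $j$, then $j/r\le Q\{C(f,s)\}\le(j+d)/r$. As $r\ge\lambda$, all members of $\Fc$ satisfy $|Q(C)-1/2|\le(a+d)/\lambda$.

For two sets that come from the same facet,
\[
\lambda^2Q\{C(f,s)\sd C(f,s')\}=\|z\|_1,\qquad z=(\lambda^2/r)(s-s')\in\Z^I,
\]
and $\sum_{z\in\Z^d}e^{-\|z\|_1}\le3^d$. Two sets that come from different facets are at distance at least $1/(3r)$. Indeed, if the index sets $I$ differ, some segment is cut in its middle third by one set and is contained in, or disjoint from, the other. If the index sets agree, the facets are opposite, and the sets differ on a whole segment. It follows that
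\[
F\{\lambda^2/(4r)\}^d\le|\Fc|\le2r^d(\lambda^2/r)^d=2\lambda^{2d}.
\]
Since $e^{-\lambda^2/(3r)}\le\lambda^{-2d}$, the sums in Lemma~\ref{lem:second} are at most $3^d+2$. That lemma gives the result.
\end{proof}

To prove Theorem~\ref{thm:poly}, we must reduce a configuration of $\lambda^2$ points to the size allowed in Proposition~\ref{prop:segments}. Independent sampling would change the levels too much. We sample instead along an ordering with few crossings, as is done for $\eps$-approximations by \citet{MWW93}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:poly}]
Write $m=m_\lambda$. In view of Theorem~\ref{thm:upper}, it suffices to show that, for large $\lambda$,
\begin{equation}\label{eq:two}
N(m)\le2^d\Phi(m)\qquad\text{and}\qquad T(\lambda)\ge c\,\Phi(m)\lambda^{-1}e^{-2\lambda^2}.
\end{equation}

Take $x_1,\dots,x_m$ that attain $N(m)$. By adding a small positive constant, each trace can be realized by a polynomial that vanishes at none of the points. All traces therefore survive a small perturbation into general position. For a balanced trace $S$, the cone
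\[
\{g\in V:\ g(x_i)\ge0\text{ for }i\in S,\ \ g(x_i)\le0\text{ for }i\notin S\}
\]
is nonzero and contains no line, so it has an extreme ray. This ray is a facet with level between $|S|-d$ and $|S|$. It determines $S$ except at its $d$ zeros. For $m\ge(d+1)^2$, this proves the first inequality in \eqref{eq:two}.

For the second, take points $x_1,\dots,x_m$ that attain $\Phi(m)$, and a basis $1,\varphi_1,\dots,\varphi_d$ of $V$. Order the points by applying (F5) to their images under $(\varphi_1,\dots,\varphi_d)$. Put $b=\lceil(\log\lambda)^2\rceil$, and cut the sequence into $\lfloor m/b\rfloor$ consecutive blocks. All blocks have size $b$, except the last, whose size is in $[b,2b)$. Choose a uniformly random $d$-subset of each block, independently. The chosen points form a configuration $R$ in general position, of size $r=d\lfloor m/b\rfloor$. For large $\lambda$, we have $\lambda\le r\le\lambda^2/(6d\log\lambda)$, and $r/\lambda\sim d\lambda/b$ as $\lambda\to\infty$.

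Let $f$ be a facet of the original points, with level $j$ such that $|j-m/2|\le2\sqrt m$. With probability at least $(2b)^{-d}$, all its $d$ zeros belong to $R$. Condition on this event. Then $f$ is a facet of $R$, and its level $j'$ in $R$ is a sum of independent contributions in $[0,d]$, one from each block. A block of size $b$ without zeros of $f$ contributes on average $d/b$ times its contribution to $j$. There are at most $d+1$ other blocks. Hence $|\Exp j'-dj/b|\le2d(d+1)$, and, for large $\lambda$,
\[
|\Exp j'-r/2|\le2d\sqrt m/b+K\le3r/\lambda .
\]
The contribution of a block is deterministic if $\ind\{f>0\}$ is constant on it. By (F5),
\[
\Var j'\le Km^{1-1/d}=o\{(r/\lambda)^2\}.
\]
For large $\lambda$, Chebyshev's inequality thus gives $|j'-r/2|\le4r/\lambda$ with conditional probability at least $1/2$.

Consequently, some choice of $R$ has at least $(2b)^{-d}\Phi(m)/2$ facets with level within $4r/\lambda$ of $r/2$. Since $\lambda^2/r\ge b/(2d)$, Proposition~\ref{prop:segments} with $a=4$ yields the second inequality in \eqref{eq:two}.
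\end{proof}

\section{Proof of Corollary~\ref{cor:half}}\label{app:half}

Write $m=m_\lambda$. By Theorem~\ref{thm:poly}, $e^{2\lambda^2}T(\lambda)\asymp\Phi(m)/\lambda$.

We begin with \eqref{eq:halving}, using two standard padding arguments. Adding two remote points in opposite generic directions preserves all halving facets. Hence there are $r\in[\lambda,\lambda+2]$ points with at least $h_d(\lambda)$ halving facets. Proposition~\ref{prop:segments} with $a=d$ gives the lower bound. Next, consider the facets of a fixed level $j$ of $m$ points, and add $|m-d-2j|\le m$ remote points near one generic direction. For this direction or the opposite one, at least half of these facets become halving. Thus $\Phi(m)\le2(4\sqrt m+1)h_d(2m)$, which gives the upper bound.

\citet{Tot01} proved that $h_d(x)\ge x^{d-1}e^{c\sqrt{\log x}}$ for large $x$. Together with \eqref{eq:halving}, this gives the lower bound in \eqref{eq:explicit} and the stated equivalence.

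For $m$ points in the plane, any $w$ consecutive levels contain $O(m^{4/3}w^{2/3})$ facets \citep{Dey98,AAHSW98}. Hence $\Phi(m)\le Km^{5/3}$, and $e^{2\lambda^2}T(\lambda)\le K\lambda^{7/3}$.

For $d\ge3$, we apply the argument of \citet{BFL90} and \citet{ABFK92} to a band of levels. It uses two facts; see \citet[Chapters~9 and~11]{Mat02} and \citet{Wel01}. The first is the second selection lemma. It provides $s>0$, depending only on $d$, with the following property: given $\alpha m^d$ full-dimensional simplices spanned by $m$ generic points of $\R^{d-1}$, some point is interior to at least $c\alpha^sm^d-Km^{d-1}$ of them. The second is Lov\'asz's lemma: for $m$ points of $\R^d$, a generic line meets at most $Km^{d-1}$ of the simplices spanned by the facets of any one level.

Write $\Phi(m)=2\alpha m^d$, and project an extremal configuration along a generic direction. Each simplex corresponds to at most two facets. The first fact thus gives a generic line that meets at least $c\alpha^sm^d-Km^{d-1}$ simplices from the at most $4\sqrt m+1$ levels counted by $\Phi(m)$. By the second fact, $\alpha^s\le Km^{-1/2}$. Therefore $\Phi(m)\le Km^{d-1/(2s)}$, and the upper bound in \eqref{eq:explicit} holds with $\eps_d=1/s$. \qed

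\end{document}
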